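\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Pt}{\mathsf{P}}
\newcommand{\NP}{\mathsf{NP}}
\newcommand{\coNP}{\mathsf{coNP}}
\newcommand{\coNPpoly}{\mathsf{coNP/poly}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\cone}{\operatorname{cone}}
\newcommand{\sign}{\operatorname{sign}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\ve}[1]{\mathbf{#1}}

\title{Kernel Lower Bounds via Hidden Lookups}
\author{Claude}
\date{Autonomous unpublished manuscript}

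\begin{document}
\maketitle

\begin{abstract}
Makespan minimization on identical machines has a kernel of size polynomial in the longest processing time $p_{\max}$, even when the numbers of jobs and machines are written in binary. Knop and Kouteck\'y derived this from a kernel for huge $N$-fold integer programming, under the condition that the separation problem of the Configuration LP is easy. Can the condition be dropped? Can the kernel be made polynomial in the number of job types and $\log p_{\max}$?

We show that both answers are negative unless $\NP=\coNP$. The standard tool, an OR-composition, cannot prove this (unless the polynomial hierarchy collapses), because the hard problems have cheap oracle communication protocols.

We instead prove a general incompressibility theorem. Unless $\NP=\coNP$, a table cannot be compressed if the position to be read is hidden in the witness of a short $\NP$ statement. The proof turns any such compression into a deterministic reduction from satisfiability to finding collisions.

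The theorem also weakens the hypothesis of the composition framework itself. We prove that a deterministic AND-compression of an $\NP$-hard language implies $\NP=\coNP$, where Drucker's theorem gives $\NP\subseteq\coNPpoly$. For example, \textsc{Treewidth} has no polynomial kernel unless $\NP=\coNP$. No relativizing proof can improve the conclusion to $\Pt=\NP$.
\end{abstract}

\section{Introduction}

Before a hard instance is handed to an exact solver, one tries to make it smaller. Parameterized complexity measures the success of this step by the notion of a \emph{kernel}~\cite{FLSZ}: a polynomial-time algorithm which replaces an instance with parameter $k$ by an equivalent instance of size at most $g(k)$. The kernel is \emph{polynomial} if $g$ is.

Almost all evidence against polynomial kernels comes from one method. Many instances of an $\NP$-hard problem are \emph{composed} into one instance which has a small parameter and expresses their OR or their AND~\cite{BDFH,BJK}. A polynomial kernel then implies $\NP\subseteq\coNPpoly$, by the theorems of Fortnow and Santhanam~\cite{FS} for OR and of Drucker~\cite{Drucker} for AND. The method has two limitations. First, it rests on a non-uniform hypothesis, although a kernel is a uniform algorithm. Second, an OR-composition also excludes cheap interactive protocols~\cite{DvM}, so it is of no use for a problem which has such a protocol. We give a method with neither limitation.

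We arrive at it through scheduling. Knop and Kouteck\'y~\cite{KK} gave a kernel for makespan minimization whose size is polynomial in the longest processing time $p_{\max}$. It works even in the \emph{high-multiplicity} encoding, where jobs come in $\tau$ types and only the number of jobs of each type is recorded. Writing down the types takes just $O(\tau\log p_{\max})$ bits, so one may hope for a kernel polynomial in this much smaller quantity. This would require shrinking the multiplicities, and we show that it cannot be done:

\begin{corollary}\label{cor:makespan}
Unless $\NP=\coNP$, the problem $P|HM|C_{\max}$ has no polynomial kernel when parameterized by $\tau+\log p_{\max}$.
\end{corollary}

Let us define the problems. We are given $m$ identical machines and, for each $j\in[\tau]$, a number $n_j$ of jobs with processing time $p_j\geq1$ and weight $w_j$. All numbers are in binary. A schedule runs every job without interruption on one machine, and a machine runs one job at a time. In $P|HM|C_{\max}$ we ask whether all jobs can finish by a given time $B$. In $P|HM|\sum w_jC_j$ we ask whether the weighted sum of completion times can be kept within a given bound.

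The kernel of~\cite{KK} comes from a more general one, for \emph{huge $N$-fold integer programming} (IP) parameterized by the block dimensions $r,s,t$, the number of block types, and the largest coefficient $\|E\|_\infty$. That result is conditional: it assumes a polynomial-time algorithm for the separation problem of the Configuration LP. We prove that the condition cannot be removed. Our bounds hold even for \emph{compressions}, whose output may be an instance of any other problem.

\begin{theorem}\label{thm:scheduling}
Unless $\NP=\coNP$, none of the following has a polynomial compression:
\begin{enumerate}
\item feasibility of huge $N$-fold IP with one block type, $0/1$ variables, and $\|E\|_\infty\le2$, parameterized by $r+s+t$;
\item high-multiplicity \textsc{Vector Packing} with capacities at most $4$, parameterized by the dimension plus the number of item types;
\item $P|HM|C_{\max}$ parameterized by $\tau+\log B$;
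\item $P|HM|\sum w_jC_j$ with $w_j=p_j$, parameterized by $\tau+\log p_{\max}$.
\end{enumerate}
\end{theorem}

Each hard instance consists of $N$ copies of a small instance, so the only large object in it is the number $N$. In an \emph{oracle communication protocol}~\cite{DvM}, a polynomial-time player holds the input and talks to an unbounded helper who does not see it. With such help the multiplicities can be shrunk:

\begin{theorem}\label{thm:protocol}
Problems 1--3 of Theorem~\ref{thm:scheduling} have oracle communication protocols of cost polynomial in the parameter. Hence no $\NP$-hard language OR-cross-composes into any of them, unless $\NP\subseteq\coNPpoly$.
\end{theorem}

We know of no earlier problem which was shown to have such a protocol but no polynomial compression.

\subparagraph{Hidden Lookups.}
Theorem~\ref{thm:scheduling} follows from our main result, which has nothing to do with scheduling. Consider a Boolean circuit $\Gamma$ which, on each input, either rejects or outputs a number. Let $\val(\Gamma)$ be the set of numbers it can output. In a \emph{hidden lookup} we are given $\Gamma$ and a table $X=(X_0,\dots,X_{T-1})\in\{0,1\}^T$. We are promised that $\val(\Gamma)=\{j\}$ for some $j<T$, and we want to know $X_j$. An unbounded helper could simply announce $j$. A compression, however, has to decide what to keep of $X$ without being told.

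Formally, a \emph{sketch} is a deterministic polynomial-time algorithm $\K$ such that, whenever $\val(\Gamma)=\{j\}$ with $j<T$ and $X,X'\in\{0,1\}^T$,
\[
\K(\Gamma,X)=\K(\Gamma,X')\quad\Longrightarrow\quad X_j=X'_j .
\]

\begin{theorem}[Hidden lookup]\label{thm:lookup}
If, for some $\varepsilon>0$, there is a sketch whose output has length at most $T^{1-\varepsilon}|\Gamma|^{O(1)}$, then $\NP=\coNP$.
\end{theorem}

The proof has two parts. Two tables with the same sketch certify that a position where they differ is not the hidden one. Such pairs exist by the pigeonhole principle, and they let us narrow the value of $\Gamma$ down to a short list. This only helps for circuits with a single value, whereas a formula may have many satisfying assignments. Isolating one of them at random would lose the conclusion $\NP=\coNP$. We therefore hide a different object: the \emph{affine hull} of all satisfying assignments, which is unique. From a short list containing it we either find a satisfying assignment, or a linear equation which can safely be added to the formula.

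\subparagraph{Compositions.}
A hidden lookup is easily written as an AND of short $\NP$ statements, and in fact as any non-trivial symmetric combination of them. This gives the following.

\begin{theorem}\label{thm:and}
Let $L$ be $\NP$-hard and $\varepsilon>0$. For each $\ell\geq1$, let $f_\ell\colon\{0,1\}^\ell\to\{0,1\}$ be the AND function or, more generally, any non-constant symmetric function, with the family computable in polynomial time. Suppose that a deterministic polynomial-time algorithm maps all tuples $(x_1,\dots,x_\ell)$ of strings of length at most $n$ to strings of length at most $\ell^{1-\varepsilon}n^{O(1)}$, and that its output belongs to a fixed language exactly when $f_\ell([x_1\in L],\dots,[x_\ell\in L])=1$. Then $\NP=\coNP$.
\end{theorem}

Thus the AND-conjecture of Bodlaender et al.~\cite{BDFH} follows from $\NP\neq\coNP$. The proof is elementary, and it needs neither information theory nor statistical zero knowledge.

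\subparagraph{Other Applications.}
Existing lower bounds inherit the weaker hypothesis, with no change to their reductions.

\begin{corollary}\label{cor:cross}
If an $\NP$-hard language AND-cross-composes into a parameterized problem $Q$, then $Q$ has no polynomial compression unless $\NP=\coNP$. In particular, this holds for \textsc{Treewidth}, \textsc{Pathwidth}, and \textsc{Cutwidth} parameterized by the width.
\end{corollary}

The same goes for every problem to which such a $Q$ reduces with polynomial growth of the parameter. We also show that a relativizing proof cannot replace $\NP=\coNP$ by $\Pt=\NP$ in Theorem~\ref{thm:and} (Proposition~\ref{prop:oracle}).

\subparagraph{Related Work---Lower Bounds.}
The theorems of~\cite{FS,DvM,Drucker}, and Dell's streamlined proof~\cite{Dell} of the last one, all conclude with a non-uniform collapse. In return, they also cover certain randomized or co-nondeterministic compressions, which we do not treat. Under $\Pt\neq\NP$, Chen, Flum, and M\"uller~\cite{CFM} and Fernau et al.~\cite{Fernau} exclude polynomial kernels that increase the parameter by at most a constant. General kernels can be excluded under $\Pt\neq\NP$ when satisfiability reduces to instances with a logarithmic parameter, as for \textsc{Edge Clique Cover}~\cite{CPP}. For a problem solvable in time $2^{\poly(k)}$ times a polynomial, such a reduction would put satisfiability in quasi-polynomial time.

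Several of our ingredients have a history. Harnik and Naor~\cite{HN} built collision-resistant hash functions from one-way functions and instance compression, by compressing a table whose index is hidden in a commitment. Our Lemma~\ref{lem:eliminate} is a worst-case form of their observation that a collision rules out an index. Pruning a tree of prefixes goes back to work on sparse sets~\cite{Berman,Fortune,Mahaney}, as does trying all values of an unknown count. Sivakumar~\cite{Sivakumar} used short lists of candidates to solve uniquely satisfiable formulas. Adding linear equations to a formula is the idea of Valiant and Vazirani~\cite{VV}, who choose them at random.

\subparagraph{Related Work---Scheduling.}
Goemans and Rothvoss~\cite{GR} solved $P|HM|C_{\max}$ in polynomial time for constant $\tau$, and Koana and Kumabe~\cite{KoanaKumabe} recently proved it fixed-parameter tractable in $\tau$. Under the Exponential Time Hypothesis the dependence on $\tau$ must be doubly exponential~\cite{JOP}, which excludes a polynomial kernel for $\tau$ alone. That argument relies on long processing times and does not apply once their encoding length is in the parameter. Huge $N$-fold IP was solved through its Configuration LP by Knop et al.~\cite{KKLMO}.

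\section{Preliminaries}

We write $[n]=\{1,\dots,n\}$, and $\ve1$ for the all-ones vector. Logarithms are binary. Algorithms are deterministic unless stated otherwise, and $\NP$-hardness refers to many-one reductions. We use Chebyshev's estimate that the number of primes up to $x$ is $\Theta(x/\log x)$.

\subsection{Compressions, Compositions, and Protocols}

A \emph{compression} of a parameterized problem is a polynomial-time many-one reduction to an arbitrary language. It is \emph{polynomial} if the length of its output is polynomial in the parameter. Every polynomial kernel is a polynomial compression. The only consequence of correctness that we use is that instances with equal outputs have equal answers.

A \emph{polynomial equivalence relation} is decidable in polynomial time and splits the strings of length at most $n$ into $\poly(n)$ classes. An \emph{AND-cross-composition}~\cite{BJK} of $L$ into $Q$ is a polynomial-time algorithm which receives $\ell$ strings of length at most $n$ from one class of such a relation. It returns an instance of $Q$ with parameter $\poly(n+\log\ell)$, which is a yes-instance if and only if all the strings are in $L$. OR-cross-compositions are defined analogously.

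In an oracle communication protocol, Alice holds the input and runs in polynomial time. Bob is computationally unbounded and knows only what Alice sends him. They cooperate so that Alice learns the answer. The \emph{cost} is the number of bits sent by Alice.

\begin{proposition}[Dell and van Melkebeek~\cite{DvM}]\label{prop:dvm}
Let $\ell=\ell(n)\geq1$ be polynomially bounded. If deciding whether one of $\ell$ strings of length at most $n$ belongs to $L$ has a protocol of cost $O(\ell\log\ell)$, then $L\in\coNPpoly$.
\end{proposition}

\subsection{Huge $N$-fold IP and Vector Packing}

We need huge $N$-fold IP only with one block type and no objective. The input consists of matrices $E_1\in\Z^{r\times t}$ and $E_2\in\Z^{s\times t}$, integer vectors $\ve b^0,\ve b^1,\ve l,\ve u$, and a number $N$ in binary. We ask for \emph{bricks} $\ve x^1,\dots,\ve x^N\in\Z^t$ with
\[
\sum_{h=1}^N E_1\ve x^h=\ve b^0,\qquad E_2\ve x^h=\ve b^1,\quad \ve l\le\ve x^h\le\ve u\quad\text{for all }h\in[N].
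\]
Here $\|E\|_\infty$ is the largest absolute value of an entry of $E_1$ or $E_2$.

In high-multiplicity \textsc{Vector Packing}, items are nonzero vectors in $\N^d$, given by types with binary multiplicities. They must be distributed into a given number of bins, so that the sum in each bin is at most a common capacity vector.

The next two facts are used only for Theorem~\ref{thm:protocol}.

\begin{proposition}[Frank and Tardos~\cite{FT}]\label{prop:ft}
Given $\ve b\in\Z^d$ and an integer $M\geq 2$, one can find in polynomial time $\tilde{\ve b}\in\Z^d$ with $\|\tilde{\ve b}\|_\infty\le2^{O(d^3)}M^{O(d^2)}$ such that $\sign(\ve z\cdot\ve b)=\sign(\ve z\cdot\tilde{\ve b})$ for all $\ve z\in\Z^d$ with $\|\ve z\|_1<M$.
\end{proposition}

\begin{proposition}[Eisenbrand and Weismantel~\cite{EW}]\label{prop:ew}
Let $A$ be an integer matrix with $d$ rows and entries at most $\Delta$ in absolute value. Let $\ve y$ be a vertex of $\{\ve x\geq\ve0\mid A\ve x=\ve b\}$. If this polyhedron contains an integer point, then it contains one within $\ell_1$-distance $d(2d\Delta+1)^d$ of $\ve y$.
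\end{proposition}

\subsection{Circuits and Collisions}

A circuit $\Gamma$ as in the introduction has one output bit which signals rejection, and further output bits which are read as a nonnegative integer. Its \emph{size} $|\Gamma|\geq2$ is the length of its encoding. The size bounds the numbers of inputs, gates, and outputs, and it does not grow when outputs are dropped. We call $\Gamma$ \emph{single-valued} if $|\val(\Gamma)|=1$. Note that many inputs may produce the one value.

The search problem \textsc{Collision} asks, given a circuit $F\colon\{0,1\}^m\to\{0,1\}^{m-1}$, for $X\neq X'$ with $F(X)=F(X')$. It defines the class $\mathsf{PWPP}$~\cite{Jerabek}. A solution always exists and can be checked in polynomial time. A \emph{collision algorithm} is a deterministic algorithm with an oracle for \textsc{Collision} which is correct and runs in polynomial time, whichever valid solutions the oracle returns.

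\section{Reducing Hidden Lookups to High-Multiplicity Scheduling}\label{sec:scheduling}

In this section we derive Theorem~\ref{thm:scheduling} from Theorem~\ref{thm:lookup}. We store the table in the prime factorization of a single number $N$. We then build a small instance such that $N$ copies of it are feasible exactly when the hidden prime divides $N$.

\subsection{From Indices to Primes}

The small instance must know which prime belongs to an index, but it has no room for a list of $T$ primes.

\begin{lemma}\label{lem:primes}
For all sufficiently large $T$, one can construct in time $\poly(T)$ a circuit of size $\poly(\log T)$ which computes an injective map $q$ from $\{0,\dots,T-1\}$ to the primes below $2T^2$.
\end{lemma}

\begin{proof}
We greedily choose shifts $z_1,z_2,\dots\in[T^2]$, at pairwise distance at least $T$, until for every $j<T$ some $j+z_i$ is prime. Suppose that $i\le\log^3T$ shifts have been chosen, and let $R$ be the set of indices not yet served. For each $j\in R$, every prime in $[T,T^2]$ equals $j+z$ for some $z\in[T^2]$. At most $2Ti$ values of $z$ are too close to an earlier shift. By Chebyshev's estimate, at least $\gamma T^2/\log T$ admissible values of $z$ make $j+z$ prime, where $\gamma>0$ is an absolute constant.

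By averaging, some admissible $z$ serves at least a $\gamma/\log T$ fraction of $R$, and we find it by exhaustive search. Hence $R$ is empty after $O(\log^2T)$ steps.

Let $q(j)=j+z_i$ for the least $i$ such that this number is prime. The intervals $[z_i,z_i+T)$ are disjoint, so $q$ is injective. Since primality is decidable in polynomial time~\cite{AKS}, a circuit of size $\poly(\log T)$ with the shifts built in computes $q$.
\end{proof}

\subsection{The Huge $N$-fold IP Model}

\begin{lemma}\label{lem:system}
Given a circuit $\Gamma$, one can compute in polynomial time matrices $A\in\{0,1,2\}^{s\times t}$ and $D\in\{0,1,2\}^{r\times t}$ with the following properties. Every row of $A$ has sum $5$, and every row of $D$ has sum between $1$ and $4$. If $\val(\Gamma)=\{c\}$ with $c\geq1$, then for each $N\geq1$ the system
\begin{equation}\label{eq:system}
\sum_{h=1}^N D\ve x^h=N\cdot\ve1,\qquad A\ve x^h=3\cdot\ve1,\quad\ve x^h\in\{0,1\}^t\quad\text{for all }h\in[N]
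\end{equation}
is feasible if and only if $c$ divides $N$.
\end{lemma}

\begin{proof}
Let the values of $\Gamma$ have $r$ bits. We build a circuit of NAND gates whose inputs are an input $w$ of $\Gamma$, a switch $e$, and carry bits $z_1,\dots,z_{r-1}$. It has distinct gates computing $\bar z_i=1-z_i$ and bits $y_0,\dots,y_{r-1}$. The number $\sum_i2^iy_i$ is the output of $\Gamma$ on $w$ if $e=1$ and $\Gamma$ does not reject $w$. Otherwise it is $0$. Under the promise, its possible values are exactly $0$ and $c$, whatever the carry bits are.

A brick has one variable for each input and each gate, and a slack variable $\xi_g$ for each gate $g$. For a gate $g$ with inputs $a$ and $b$, the matrix $A$ has the row
\[
x_a+x_b+2x_g+\xi_g=3 .
\]
For $x_a,x_b,x_g\in\{0,1\}$, a suitable $\xi_g\in\{0,1\}$ exists if and only if $x_g=\neg(x_a\wedge x_b)$. So the $0/1$ solutions of $A\ve x=3\cdot\ve1$ are the computations of the circuit.

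For $0\le i<r$, row $i$ of $D$ is $y_i+2z_{i+1}+\bar z_i$, where the terms with $z_r$ and $\bar z_0$ are omitted. Let $Y_i$ and $Z_i$ be the sums of $y_i$ and $z_i$ over all bricks, and put $Z_0=N$ and $Z_r=0$. The linking constraints of~\eqref{eq:system} then read
\begin{equation}\label{eq:carry}
Y_i+2Z_{i+1}=Z_i\qquad(0\le i<r).
\end{equation}
Multiplying by $2^i$ and summing gives $\sum_i2^iY_i=N$. Each brick contributes $0$ or $c$ to this sum, so $c$ divides $N$.

Conversely, if $c$ divides $N$, let $N/c$ bricks contribute $c$ and the others $0$. The numbers $Z_i=\sum_{j\geq i}2^{j-i}Y_j$ lie in $[0,N]$ and satisfy~\eqref{eq:carry}. Set $z_i=1$ in exactly $Z_i$ bricks.
\end{proof}

\subsection{The Packing and Scheduling Models}

In a packing problem the total number of items of each type is prescribed, while the total use of a variable in~\eqref{eq:system} is unknown. We therefore add a second group of bins, which receives the complements of the bricks.

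\begin{lemma}\label{lem:packing}
Given $A$, $D$, and $N$ as in Lemma~\ref{lem:system}, one can construct in polynomial time
\begin{enumerate}
\item a \textsc{Vector Packing} instance with capacities at most $4$, and with dimension and number of item types $O(r+s+t)$, and
\item a $P|HM|C_{\max}$ instance with $\tau+\log B=O(r+s+t)$, $p_{\max}\le B$, and $\sum_jn_jp_j=mB$,
\end{enumerate}
each of which is a yes-instance if and only if~\eqref{eq:system} is feasible.
\end{lemma}

\begin{proof}
Let $V_i$ be the sum of row $i$ of $D$. There are $2N$ bins. We use one coordinate for each variable $j$, one marker coordinate, one coordinate for each row $g$ of $A$, and three coordinates for each row $i$ of $D$. The items are listed below, and all entries not shown are zero. The item $J_j$ is nonzero in only its own variable coordinate, and $U_i,U'_i$ are nonzero only in coordinates of their own row $i$.
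\[
\begin{array}{c|c|cccccc}
\text{item}&\text{copies}&\text{var.\ }j&\text{marker}&\text{gate }g&\text{value }i&\text{guard }i&\text{guard}'\,i\\\hline
J_j&N&1&&A_{g,j}&D_{i,j}&&\\
M&N&&1&&&&4\\
M'&N&&1&1&&4&\\
U_i&N(V_i-1)&&&&1&1&\\
U'_i&N&&&&1&&1\\\hline
\text{capacity}&&1&1&3&V_i&4&4
\end{array}
\]

Given a solution of~\eqref{eq:system}, we fill two bins for each $h\in[N]$. The first gets $M$, the items $J_j$ with $x^h_j=1$, and $V_i-(D\ve x^h)_i$ copies of each $U_i$. The second gets $M'$, the items $J_j$ with $x^h_j=0$, and $(D\ve x^h)_i$ copies of each $U'_i$. The gate loads are $3$ and $(5-3)+1=3$, the value loads are $V_i$, and the remaining capacities are clearly respected. The linking constraints ensure that exactly the available copies are used.

Conversely, take any packing. The total loads in the marker, gate, and value coordinates are $2N$, $6N$, and $2NV_i$, so these coordinates are full in every bin. Hence exactly $N$ bins contain $M$, and the others contain $M'$. Let $\ve x^1,\dots,\ve x^N\in\{0,1\}^t$ count the items $J_j$ in the bins with $M$. The gate coordinates give $A\ve x^h=3\cdot\ve1$. The guards force all copies of $U_i$ into these bins and keep all copies of $U'_i$ out of them. The value coordinates thus give $\sum_h\bigl(V_i-(D\ve x^h)_i\bigr)=N(V_i-1)$, which is the $i$-th linking constraint. This proves the first part.

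For the second part, note that no coordinate has total load above $2N$ times its capacity. Add unit vectors as items until equality holds in every coordinate. This does not change the answer. Number the coordinates $0,\dots,d-1$, and let $\beta_0,\dots,\beta_{d-1}\le4$ be the capacities. Turn each item $\ve a$ into a job of length $\sum_i5^ia_i$, and set $m=2N$ and $B=\sum_i5^i\beta_i$. Every item fits into an empty bin, so $p_{\max}\le B$. A packing yields a schedule of makespan $B$.

Now take a schedule of makespan at most $B$. We show by downward induction on $i$ that every machine has load exactly $\beta_i$ in coordinate $i$. Suppose this holds for all coordinates above $i$, and let $\lambda$ be the load of some machine in coordinate $i$. Then
\[
5^i\lambda\le\sum_{i'\le i}5^{i'}\beta_{i'}<5^i(\beta_i+1),
\]
so $\lambda\le\beta_i$. The total load in coordinate $i$ is $m\beta_i$, so equality holds on all machines. The schedule is therefore a packing.
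\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:scheduling} and Corollary~\ref{cor:makespan}]
Let $(\Gamma,X)$ be given. By padding $X$ we may assume that $T$ is large enough for Lemma~\ref{lem:primes}. Let $\Gamma'$ output $q(j)$ whenever $\Gamma$ outputs some $j<T$, and reject otherwise. Let
\[
N=\prod_{j:\,X_j=1}q(j).
\]
This number has $O(T\log T)$ bits. If $\val(\Gamma)=\{j\}$ with $j<T$, then $\val(\Gamma')=\{q(j)\}$, and $q(j)$ divides $N$ if and only if $X_j=1$.

Apply Lemmas~\ref{lem:system} and~\ref{lem:packing} to $\Gamma'$ and $N$. In polynomial time we obtain instances of problems 1--3 with parameter $\poly(|\Gamma|+\log T)$. Under the promise, they are yes-instances exactly when $X_j=1$.

For problem 4, take the same jobs with $w_j=p_j$. A schedule without idle time and with machine loads $\lambda_1,\dots,\lambda_m$ has value $\frac12\sum_i\lambda_i^2+\frac12\sum_jn_jp_j^2$, regardless of the order of the jobs. Since $\sum_i\lambda_i=mB$, this is at most $\frac12mB^2+\frac12\sum_jn_jp_j^2$ if and only if all loads equal $B$.

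A polynomial compression for any of the four problems thus gives a sketch of length $\poly(|\Gamma|+\log T)\le T^{1/2}|\Gamma|^{O(1)}$, and Theorem~\ref{thm:lookup} yields $\NP=\coNP$. The corollary follows because $p_{\max}\le B$ in our instances.
\end{proof}

\section{Incompressibility of Hidden Lookups}\label{sec:lookup}

We now prove Theorem~\ref{thm:lookup}. In Lemmas~\ref{lem:eliminate}--\ref{lem:hull} we assume a sketch $\K$ of length at most $T^{1-\varepsilon}|\Gamma|^{O(1)}$. The length bound may be assumed on all inputs, including those which violate the promise, since we can truncate the output.

\subsection{Reducing by Collisions}

\begin{lemma}\label{lem:eliminate}
There are a polynomial $\lambda$ and a collision algorithm with the following property. Given $\sigma\geq2$ in unary, a circuit $\Gamma$ of size at most $\sigma$, and a set $U$ of $\lambda(\sigma)$ integers from $[0,2^\sigma)$, it returns an element $u\in U$ such that $\val(\Gamma)\neq\{u\}$.
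\end{lemma}

\begin{proof}
Write $\lambda=\lambda(\sigma)$. We first hash $U$ into a short table. The difference of two distinct elements of $U$ has fewer than $\sigma$ prime divisors. Hence, for one of the first $\sigma\lambda$ primes $p$, fewer than $\lambda/2$ unordered pairs from $U$ are congruent modulo $p$. We find such a $p$ by exhaustive search. The set $J=\{u\bmod p\mid u\in U\}$ has more than $\lambda/2$ elements, and $p=O(\sigma\lambda\log(\sigma\lambda))$.

Let $\Gamma_p$ be $\Gamma$ with its output reduced modulo $p$. On $\Gamma_p$ and any table of length $p$, the sketch has length at most
\[
p^{1-\varepsilon}(\sigma+\log p)^{O(1)}\le\lambda^{1-\varepsilon}(\sigma\log\lambda)^{O(1)} .
\]
We fix $\lambda=\sigma^c$, with the constant $c$ so large that this bound is below $\lambda/2-2$.

Define $F\colon\{0,1\}^J\to\{0,1\}^{|J|-1}$ as follows. Extend $X\in\{0,1\}^J$ by zeros to a table of length $p$, compute $\K(\Gamma_p,X)$, and append a one followed by zeros. The padding is injective, and a circuit for $F$ can be built in polynomial time. The oracle returns $X\neq X'$ with $\K(\Gamma_p,X)=\K(\Gamma_p,X')$. Choose $j\in J$ with $X_j\neq X'_j$, and return some $u\in U$ with $u\bmod p=j$.

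If we had $\val(\Gamma)=\{u\}$, then $\val(\Gamma_p)=\{j\}$, and the definition of a sketch would give $X_j=X'_j$.
\end{proof}

\begin{lemma}\label{lem:list}
There is a collision algorithm which, given any circuit $\Gamma$, outputs a list of numbers that contains the value of $\Gamma$ if $\Gamma$ is single-valued.
\end{lemma}

\begin{proof}
Let $\sigma=|\Gamma|$, and let the values of $\Gamma$ have $n\le\sigma$ bits. Let $\Gamma^{(i)}$ output only the $i$ most significant of them. Starting with $U_0=\{0\}$, we compute sets $U_1,\dots,U_n$ of size less than $\lambda(\sigma)$.

To obtain $U_i$, begin with $\{2u,2u+1\mid u\in U_{i-1}\}$. While the set has at least $\lambda(\sigma)$ elements, apply Lemma~\ref{lem:eliminate} to $\Gamma^{(i)}$ and any $\lambda(\sigma)$ of them, and delete the element returned.

If $\Gamma$ is single-valued, then so is each $\Gamma^{(i)}$, and its value is never deleted. By induction it belongs to $U_i$. We output $U_n$.
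\end{proof}

\subsection{Reducing by Affine Hulls}

The list of Lemma~\ref{lem:list} is meaningless for a circuit with several values. The next lemma shows that single-valued circuits are nevertheless enough.

\begin{lemma}[Hull cutting]\label{lem:hull}
There is a collision algorithm which finds a satisfying assignment of a given Boolean circuit $\varphi$, or correctly reports that there is none.
\end{lemma}

\begin{proof}
Let $W\subseteq\F_2^n$ be the set of satisfying assignments. We maintain an affine subspace $S\subseteq\F_2^n$, stored as at most $n$ linear equations, with the invariant
\begin{equation}\label{eq:invariant}
W\neq\emptyset\quad\Longrightarrow\quad W\cap S\neq\emptyset .
\end{equation}
Initially $S=\F_2^n$. Each round has three steps, and it either terminates or lowers the dimension of $S$.

\emph{Listing the hull.} For $d=0,\dots,n$, let $\Gamma_d$ be the following circuit. It reads $\ve w_0,\dots,\ve w_d\in\F_2^n$ and rejects unless these points lie in $W\cap S$ and are affinely independent. Otherwise it outputs the reduced row echelon form of the matrix with rows $(1,\ve w_i)$, which is a canonical description of their affine hull. The size of $\Gamma_d$ is bounded by a fixed polynomial in $|\varphi|$, the same in all rounds.

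Apply Lemma~\ref{lem:list} to every $\Gamma_d$. Let $\mathcal H$ be the family of all nonempty affine subspaces of $S$ whose descriptions occur in the lists, and let $M=|\mathcal H|$.

Suppose that $W\neq\emptyset$. Let $H^*$ be the affine hull of $W\cap S$, and let $d$ be its dimension. The set $W\cap S$ contains $d+1$ affinely independent points, and any $d+1$ such points span $H^*$. Thus $\Gamma_d$ is single-valued, and $H^*\in\mathcal H$.

\emph{Small candidates.} Evaluate $\varphi$ on all points of every $H\in\mathcal H$ with $|H|\le M$. This takes at most $M^2$ evaluations. If a satisfying assignment is found, return it. Otherwise, call the members with $|H|>M$ \emph{large}. If $W\neq\emptyset$, then $H^*$ must be large, because it contains a point of $W$. So if there is no large member, we report that $\varphi$ is unsatisfiable.

\emph{Large candidates.} We find $\ve a\in\F_2^n$ such that the function $\ve w\mapsto\ve a\cdot\ve w$ is non-constant on every large member. For one $H$, the vectors $\ve a$ which make the function constant on $H$ form a linear subspace of density $1/|H|<1/M$. Hence, for a uniformly random $\ve a$, the expected number of large members on which it is constant is below $1$. This expectation can be computed by Gaussian elimination, also after some coordinates of $\ve a$ have been fixed. Fixing the coordinates one by one without increasing it produces the desired $\ve a$.

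Replace $S$ by $\{\ve w\in S\mid\ve a\cdot\ve w=0\}$. The function is non-constant on a subspace of $S$, so the dimension drops by exactly one. If $W\neq\emptyset$, the function is non-constant on $H^*$. A linear function which is constant on a set is constant on its affine hull, so ours takes both values on $W\cap S$. This preserves~\eqref{eq:invariant}.

When $S$ is a single point there is no large member. The algorithm therefore stops after at most $n+1$ rounds.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lookup}]
A nondeterministic machine simulates the algorithm of Lemma~\ref{lem:hull}. It guesses and checks each oracle answer, and it accepts if the algorithm reports unsatisfiability. Valid answers always exist, and the algorithm is correct for all valid answers. So the machine accepts exactly the unsatisfiable circuits, in polynomial time. Hence $\NP=\coNP$.
\end{proof}

\subsection{Application to Compositions}

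\begin{proof}[Proof of Theorem~\ref{thm:and}]
We construct a sketch. Given $(\Gamma,X)$, let $\ell=2T$. Find $h$ with $0\le h<2T$ such that $f_\ell$ takes different values on inputs with $h$ and with $h+1$ ones. Since $L$ is $\NP$-hard, for each $i<T$ we can compute strings $\alpha_i$ and $\beta_i$ of length $\poly(|\Gamma|+\log T)$ with
\[
\alpha_i\in L\iff i\in\val(\Gamma),\qquad\qquad\beta_i\in L\iff\val(\Gamma)\setminus\{i\}\neq\emptyset .
\]
Fix also one yes-instance and one no-instance of $L$. We form a tuple of $2T$ strings and count its yes-instances under the promise $\val(\Gamma)=\{j\}$, $j<T$.

Suppose that $h\geq T$, as is the case for AND. In position $i<T$ we put $\beta_i$ if $X_i=1$, and the fixed yes-instance otherwise. The other $T$ positions get $h+1-T$ yes-instances and are filled up with no-instances. Among the $\beta_i$, only $\beta_j$ is outside $L$. So the tuple has $h+1-X_j$ yes-instances.

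Suppose that $h<T$. In position $i<T$ we put $\alpha_i$ if $X_i=1$, and the fixed no-instance otherwise. The other positions get $h$ yes-instances and are filled up with no-instances. The tuple has $h+X_j$ yes-instances.

In both cases the value of $f_\ell$ determines $X_j$. Applying the assumed algorithm to the tuple thus gives a sketch of length $T^{1-\varepsilon}\poly(|\Gamma|+\log T)\le T^{1-\varepsilon/2}|\Gamma|^{O(1)}$, and Theorem~\ref{thm:lookup} applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:cross}]
Suppose that $Q$ has a polynomial compression. Given $\ell$ strings of length at most $n$, split them into $\poly(n)$ equivalence classes. Compose each class, compress the result, and output the list of compressed strings. The list has length $\poly(n+\log\ell)$ and determines whether all the strings are in $L$. Now apply Theorem~\ref{thm:and}.

The three width problems are $\NP$-hard, and the width of a disjoint union is the largest width of its parts. So each of them AND-cross-composes into itself~\cite{BDFH}.
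\end{proof}

\section{Limits of the Lower Bounds}

\subsection{A Protocol via Configuration LP}

\begin{proof}[Proof of Theorem~\ref{thm:protocol}]
Let $k$ be the parameter. Each of the three problems asks whether a vector $\ve b\in\Z^d$ is a nonnegative integer combination of a set $\mathcal C\subseteq\Z^d$ of \emph{configurations}.

For $P|HM|C_{\max}$, Alice first rejects if some job is longer than $B$. The configurations are the vectors $(\ve c,1)$ with $\ve c\in\N^\tau$ and $\sum_jp_jc_j\le B$, and $\ve b=(n_1,\dots,n_\tau,m)$. \textsc{Vector Packing} is analogous. For huge $N$-fold IP, she rejects if an entry of $\ve b^1$ exceeds $2t$ in absolute value. The configurations are the vectors $(E_1\ve x,1)$ for feasible bricks $\ve x$, and $\ve b=(\ve b^0,N)$.

In all cases $\mathcal C$ has a description of length $\poly(k)$. Its entries are bounded in absolute value by some $\Delta\geq1$, and $d+\log\Delta\le\poly(k)$.

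Alice computes $\tilde{\ve b}$ by Proposition~\ref{prop:ft} with $M=d!\,\Delta^d+1$. She sends it to Bob together with the description of $\mathcal C$. For every linearly independent $\mathcal B\subseteq\mathcal C$ we have
\[
\ve b\in\cone(\mathcal B)\iff\tilde{\ve b}\in\cone(\mathcal B).
\]
Indeed, extend $\mathcal B$ by unit vectors to a nonsingular matrix. Membership of a vector in the cone depends only on the signs of its products with the rows of the adjugate matrix, and these rows have $\ell_1$-norm less than $M$.

Bob returns a linearly independent $\mathcal B\subseteq\mathcal C$ with $\tilde{\ve b}\in\cone(\mathcal B)$. If there is none, then $\ve b\notin\cone(\mathcal C)$ by Carath\'eodory's theorem, and Alice rejects. Otherwise she solves $\ve b=\sum_{\ve c\in\mathcal B}y_{\ve c}\ve c$ and obtains a vertex $\ve y$ of the Configuration LP.

Let $P=d(2d\Delta+1)^d$ and $v_{\ve c}=\max\{0,\lceil y_{\ve c}\rceil-P\}$. By Proposition~\ref{prop:ew}, if there is an integer solution, then there is one which uses each $\ve c\in\mathcal B$ at least $v_{\ve c}$ times. So $\ve b'=\ve b-\sum_{\ve c\in\mathcal B}v_{\ve c}\ve c$ has the same answer as $\ve b$. Moreover $\|\ve b'\|_\infty\le dP\Delta$, because $0\le y_{\ve c}-v_{\ve c}\le P$. Alice sends $\ve b'$, and Bob returns the answer. The cost is $\poly(k)$.

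Finally, suppose that an $\NP$-hard language $L$ OR-cross-composes into one of the problems. Running the protocol once for each equivalence class decides the OR of $\ell$ instances of length at most $n$ at cost $\poly(n+\log\ell)$. For a sufficiently large polynomial $\ell(n)$, Proposition~\ref{prop:dvm} gives $\NP\subseteq\coNPpoly$.
\end{proof}

\subsection{The Hypothesis $\NP\neq\coNP$}

The proofs in Section~\ref{sec:lookup} remain valid when all machines and circuits have access to an oracle. Arguments of this kind cannot reach $\Pt=\NP$.

\begin{proposition}\label{prop:oracle}
There is an oracle relative to which $\Pt\neq\NP$, and the AND of any number of satisfiability instances, given as oracle circuits of size at most $n$, can be compressed to at most $n$ bits in polynomial time.
\end{proposition}

\begin{proof}
The oracle consists of a set $A$ of strings and of the bits of a function $\kappa$. For a tuple $I$ of circuits, let $\nu(I)$ be the size of its largest member. The string $\kappa(I)$ will have length $\nu(I)$. A query to $\kappa(I)$ contains $I$, and a circuit can only query strings shorter than its own size. So the answer to $I$ depends only on the strings in $A$ shorter than $\nu(I)$, and on values $\kappa(I')$ with $\nu(I')<\nu(I)$. The \emph{default} value of $\kappa(I)$ is the all-ones string if all circuits in $I$ are satisfiable, and the all-zeros string otherwise.

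Enumerate the oracle machines $M_i$, clocked to run in time $n^i+i$. In stage $i$, choose $n$ larger than every length that occurred in earlier stages, with $n^i+i<2^n-2$. No more strings shorter than $n$ will enter $A$. In order of increasing $\nu(I)$, give the default value to every undefined $\kappa(I)$ with $\nu(I)\le n$.

Now run $M_i$ on $1^n$. Answer queries to $A$ according to the current set. When an undefined $\kappa(I)$ is queried, define it to be a string of length $\nu(I)>n$ which is neither all-zeros nor all-ones and has not been used before. If $M_i$ rejects, add to $A$ a string of length $n$ which was not queried. This affects neither the run nor any default value assigned so far.

In the limit, the language $\{1^n\mid A\cap\{0,1\}^n\neq\emptyset\}$ is in $\NP$ but not in $\Pt$ relative to the oracle. If $\kappa(I)=\kappa(I')$ with $I\neq I'$, then both values are defaults, so $I$ and $I'$ have the same answer. Hence $\kappa$ is a compression.
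\end{proof}

\begin{remark}
For a slightly larger class of compressions, our hypothesis is exactly the right one. Allow the compression to be nondeterministic, with at least one accepting path on every input and a short, correct output on every accepting path. Theorems~\ref{thm:scheduling} and~\ref{thm:and} still hold, because the machine refuting $\varphi$ can guess two accepting paths along with each collision. Conversely, if $\NP=\coNP$, then every problem in $\NP$ has such a compression to a single bit.
\end{remark}

\section{Conclusions and Research Directions}

Hidden lookups give kernel lower bounds from $\NP\neq\coNP$, both for problems with compositions and for problems where a cheap protocol stands in the way of an OR-composition. They are also easy to apply: it suffices to encode a small circuit and a long table so that only the circuit contributes to the parameter. Other problems with a small structure and a few large numbers are natural candidates.

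Several questions remain. Our jobs are exponentially long, so we do not settle whether $R|r_j,d_j|\sum w_jC_j$ has a kernel polynomial in $p_{\max}$ and the numbers of job types and machine kinds, a case left open in~\cite{KK}. Theorem~\ref{thm:protocol} excludes OR-compositions, but says nothing about AND-compositions. Finally, a hidden lookup becomes easy once short $\NP$ queries are allowed, so lower bounds for Turing kernels will need a different source of hardness.

\end{document}
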